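\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Db}{\mathsf{D}^{\mathrm{b}}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Num}{\mathrm{Num}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\sod}[1]{\langle #1 \rangle}
\newcommand{\ka}{\mathcal{A}}
\newcommand{\kb}{\mathcal{B}}
\newcommand{\kc}{\mathcal{C}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kr}{\mathcal{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sb}{\overline{S}}

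\begin{document}

\title[The Griffiths-Kuznetsov lattice]
{A Jordan-H\"older theorem for the Griffiths-Kuznetsov lattice of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a surface over a perfect field a definite lattice with Galois action. It is a birational
invariant, and it splits along every semiorthogonal decomposition. For a geometrically rational surface whose
minimal models have degree at most four, it is an irreducible root lattice of type $D$ or $E$, so exactly one
component of any decomposition carries it. We deduce a rationality criterion of Clemens-Griffiths type and a
categorical criterion which is insensitive to phantoms. We also show, on a minimal conic bundle, that the
Griffiths-Kuznetsov component itself does depend on the decomposition.
\end{abstract}

\maketitle

\section{Introduction}

Components of $\Db(X)$ which cannot be realized in codimension two have been proposed as obstructions to the
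rationality of a variety $X$ \cite{BB,Ku16}. The model is the method of Clemens and Griffiths \cite{CG}, which
works because a principally polarized abelian variety splits into indecomposable factors in only one way.
Semiorthogonal decompositions have no such Jordan-H\"older property \cite{Ku13}, not even on rational surfaces
\cite{Kr}. One must therefore either single out a decomposition, or find a structure which does not depend on it.

For geometrically rational surfaces over a perfect field $k$, the first strategy has been carried out. Auel and
Bernardara treated del Pezzo surfaces \cite{AB}, and Bernardara and Durighetto treated conic bundles \cite{BD}.
Elagin, Schneider and Shinder then constructed canonical decompositions for all surfaces and characterized
rationality in terms of their pieces \cite{ESS}. For surfaces of small degree, these invariants are obtained by
choosing a decomposition and following it along Sarkisov links. This says nothing about other decompositions,
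and it is pointed out in \cite{BD} that the chosen one is not known to be unique up to mutations. In
particular, these results do not prevent an irrational surface from having another decomposition made of points,
or of points and phantoms.

Here we follow the second strategy. Let $\Gamma$ be the absolute Galois group of $k$. By the Hodge index
theorem, the divisor classes on $\Sb$ which are orthogonal to all $\Gamma$-invariant classes form a definite
lattice. Such a lattice splits uniquely into indecomposable summands, and blowing up a closed point adds a
summand of type $A$. Discarding the summands of this form, we obtain the \emph{Griffiths-Kuznetsov lattice}
$\Lambda_S$; see Definition \ref{def:lambda}. The same construction, applied to the Euler form, gives a lattice
$\Lambda(\ka)$ for each admissible subcategory $\ka\subset\Db(S)$. It depends only on the category $\ka$.

\begin{theorem}\label{thm:lattice}
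Let $S$ be a surface over a perfect field.
\begin{enumerate}
\item A birational map $S\dashrightarrow S'$ induces an equivariant isometry $\Lambda_S\simeq\Lambda_{S'}$.
\item Every semiorthogonal decomposition $\Db(S)=\sod{\ka_1,\dots,\ka_n}$ induces an orthogonal decomposition
$\Lambda_S=\Lambda(\ka_1)\perp\dots\perp\Lambda(\ka_n)$. If $\ka_i$ is a phantom or is representable in
dimension $1$, then $\Lambda(\ka_i)=0$.
\item Suppose that $S$ is geometrically rational and minimal, of degree $d=K_S^2$. If $d\geq5$, then
$\Lambda_S=0$. If $d\leq4$, then $\Lambda_S$ is the root lattice $D_{8-d}$ when $S$ has Picard rank $2$, and it
is $D_5,E_6,E_7,E_8$ for $d=4,3,2,1$ when $S$ has Picard rank $1$.
\end{enumerate}
\end{theorem}

Since these root lattices are indecomposable, we obtain our main result.

\begin{theorem}\label{thm:main}
Let $S$ be a geometrically rational surface with a minimal model of degree at most $4$. In every semiorthogonal
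decomposition of $\Db(S)$, exactly one component $\ka$ has $\Lambda(\ka)\neq0$. We call it the \emph{essential}
component. It has the following properties.
\begin{enumerate}
\item We have $\Lambda(\ka)=\Lambda_S$, and $\ka$ is not representable in dimension $1$.
\item Let $\ka'$ be the essential component of any decomposition on any surface $S'$ birational to $S$. The
functor $\ka\to\ka'$ given by a resolution of the birational map induces an isometry
$\Lambda(\ka)\simeq\Lambda(\ka')$.
\item The geometric numerical Grothendieck group of each of the other components is a stably permutation
$\Gamma$-module.
\end{enumerate}
\end{theorem}

The lattice also decides rationality.

\begin{theorem}\label{thm:rational}
For a geometrically rational surface $S$ over a perfect field $k$, the following are equivalent.
\begin{enumerate}
\item $S$ is rational over $k$.
\item $\Db(S)$ is representable in dimension $0$.
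\item $\Db(S)$ has a semiorthogonal decomposition in which every component is a phantom or is equivalent to
$\Db(l)$ for a finite field extension $l/k$.
\item $S$ has a zero-cycle of degree $1$, and $\Lambda_S=0$.
\item $S$ has a zero-cycle of degree $1$, and there are finite $\Gamma$-sets $\Omega,\Omega'$ and an
equivariant isometry $\Pic(\Sb)\perp\ZZ[\Omega](-1)\simeq\ZZ\perp\ZZ[\Omega'](-1)$.
\end{enumerate}
\end{theorem}

The intersection form cannot be dropped from (5), as the stably rational irrational surfaces of \cite{BCSS}
show. The equivalence of (1) and (2) is proved in \cite{AB} for del Pezzo surfaces of degree at least $5$. Vial
proved that (3) implies (1) when all the fields $l$ are equal to $k$ \cite{Vi}; see also \cite{LZ} for
collections of line bundles on arbitrary surfaces. In dimension four, (2) no longer implies (1) \cite{LZZ}.

One may ask whether the essential component is unique as a category, once it has been decomposed as far as
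possible. The answer is negative, already on a minimal surface and even if phantoms are ignored. This settles
the uniqueness problem raised in \cite{BD}.

\begin{theorem}\label{thm:example}
There is a minimal conic bundle $S\to\PP^1$ over $\QQ$, of degree $-7$, with two decompositions
$$\Db(S)=\sod{\kc,\ko_S,\ko_S(F)}=\sod{\kr,\ko_S,\ko_S(D),\ko_S(2D)},$$
where $F$ is a fiber and $\kc$ is the Griffiths-Kuznetsov component of \cite{BD}. The geometric numerical
Grothendieck group of the essential component has rank $17$ in every refinement of the first decomposition, and
rank $16$ in every refinement of the second.
\end{theorem}

The proofs of Theorems \ref{thm:lattice} and \ref{thm:main} use no Sarkisov links. Their ingredients are
classical: the Galois module $\Pic(\Sb)$ and its root systems go back to Manin \cite{Ma}, and the unique
splitting of definite lattices is due to Eichler \cite{Ei}. We use the latter as Clemens and Griffiths, and
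Benoist and Wittenberg \cite{BW} over nonclosed fields, use the splitting of intermediate Jacobians. The
counterpart of Theorem \ref{thm:lattice}(2) for intermediate Jacobians can be found in \cite{BT,Pe}.

The lattice is a discrete invariant. It does not see the position of the singular fibers of a conic bundle, so
it does not determine the birational class. The method is also specific to surfaces, and we prove nothing about
categorical representability in higher dimension.

\subsection*{Notations}
The field $k$ is perfect, and $\Gamma=\mathrm{Gal}(\overline{k}/k)$. A bar denotes base change to
$\overline{k}$. Surfaces are smooth, projective and geometrically integral. Functors are derived, and
equivalences are $k$-linear and of Fourier-Mukai type. For a finite $\Gamma$-set $\Omega$, the permutation
module $\ZZ[\Omega]$ carries the form for which $\Omega$ is an orthonormal basis. The symbol $(-1)$ reverses the
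sign of a form.

\section{Basics on geometrically rational surfaces and lattices}

\subsection{Minimal surfaces}
We recall the classification of Manin and Iskovskikh; see \cite{Is79} and \cite[Ch.~IV]{Ma}.

\begin{prop}\label{prop:minimal}
A minimal geometrically rational surface $S$ of degree $d$ is of one of two kinds.
\begin{enumerate}
\item It is a del Pezzo surface and $\Pic(\Sb)^\Gamma$ has rank $1$. Then $d=9,8,6,5,4,3,2$ or $1$. The lattice
$K_S^\perp(-1)$ is accordingly
$$0,\quad A_1,\quad A_2\perp A_1,\quad A_4,\quad D_5,\quad E_6,\quad E_7\quad\text{or}\quad E_8,$$
and $\Gamma$ acts on it through the Weyl group.
\item It is a conic bundle over a curve of genus zero and $\Pic(\Sb)^\Gamma$ has rank $2$. There are $r=8-d$
singular geometric fibers, each the union of two $(-1)$-curves.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:large}
A minimal geometrically rational surface of degree at least $5$ with a zero-cycle of degree $1$ is rational.
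\end{prop}

\begin{proof}
By \cite{Is79}, the surface is a del Pezzo surface or a form of a Hirzebruch surface $\mathbb{F}_n$ with
$n\geq2$. In the first case it has a rational point \cite{Co}, and is then rational \cite[\S4]{Is96}. In the
second case the negative section is defined over $k$, so the surface is birational to $C\times\PP^1$ for a conic
$C$. This conic has a zero-cycle of degree $1$, so it is $\PP^1$.
\end{proof}

\subsection{Definite lattices}
A \emph{$\Gamma$-lattice} is a free abelian group $M$ of finite rank on which $\Gamma$ acts through a finite
quotient. Let $M^-\subset M$ be the kernel of the averaging map $M\to M^\Gamma\otimes\QQ$. The functor
$M\mapsto M^-$ commutes with direct sums. The quotient $M/M^-$ is torsion-free, and $\Gamma$ acts trivially on
it. If $M$ has a nondegenerate invariant bilinear form, then $M^-$ is the orthogonal of $M^\Gamma$.

A $\Gamma$-lattice is \emph{definite} if it is equipped with an invariant positive definite symmetric form. A
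nonzero definite $\Gamma$-lattice is \emph{indecomposable} if it is not the orthogonal sum of two nonzero
$\Gamma$-stable sublattices. The next lemma is Eichler's theorem \cite{Ei}. We recall Kneser's proof \cite{Kn},
adding the group action.

\begin{lemma}\label{lem:eichler}
A definite $\Gamma$-lattice $L$ is the orthogonal sum of indecomposable $\Gamma$-sublattices, and the set of
these sublattices is unique.
\end{lemma}

\begin{proof}
Call a nonzero vector irreducible if it is not the sum of two nonzero orthogonal vectors. By induction on the
norm, the irreducible vectors generate $L$. Join two of them if they are not orthogonal or lie in the same
$\Gamma$-orbit. The connected components of this graph generate pairwise orthogonal $\Gamma$-stable sublattices
$L_1,\dots,L_m$, whose sum is $L$.

Consider any $\Gamma$-stable orthogonal decomposition of $L$. Each irreducible vector lies in one summand, and
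joined vectors lie in the same summand. Hence each summand is a sum of some of the $L_j$. This shows both that
the $L_j$ are indecomposable and that they give the only decomposition into indecomposables.
\end{proof}

We call the $L_j$ the \emph{blocks} of $L$. A root lattice with connected Dynkin diagram is indecomposable for
any action: it is even, so its roots are irreducible, and the simple roots generate it.

For a transitive finite $\Gamma$-set $\Omega$ with $n$ elements, put
$$A(\Omega)=\ZZ[\Omega]^-=\Bigl\{\sum a_\omega\,\omega\ :\ \sum a_\omega=0\Bigr\}.$$
This is the root lattice $A_{n-1}$. Any action on $A_{n-1}$ through the Weyl group $\mathfrak{S}_n$ without
nonzero invariant vectors is of this form.

\begin{definition}
A block is \emph{negligible} if it is equivariantly isometric to some $A(\Omega)$. We denote by
$L^{\mathrm{ess}}\subset L$ the sum of the blocks which are not negligible.
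\end{definition}

By Lemma \ref{lem:eichler}, we have an equality of sublattices
\begin{equation}\label{eq:additive}
(L'\perp L'')^{\mathrm{ess}}=(L')^{\mathrm{ess}}\perp(L'')^{\mathrm{ess}}.
\end{equation}

\section{Basics on derived categories}

\subsection{Categorical representability}
Following \cite{BB}, a triangulated category is \emph{representable in dimension $m$} if it has a semiorthogonal
decomposition whose components are equivalent to admissible subcategories of derived categories of smooth
projective $k$-varieties of dimension at most $m$. These varieties need not be geometrically connected. For
$m=0$, this amounts to a decomposition into categories $\Db(l)$, with $l/k$ a finite field extension.

\subsection{Numerical Grothendieck groups}
Let $X$ be smooth and projective over $k$, and let $\Db(X)=\sod{\ka_1,\dots,\ka_n}$. The components are
admissible. By base change \cite{Ku11}, we have
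$\Db(\overline{X})=\sod{\overline{\ka}_1,\dots,\overline{\ka}_n}$, where $\overline{\ka}_i$ is the thick
subcategory generated by the pull-back of $\ka_i$. Each $\overline{\ka}_i$ is $\Gamma$-stable.

For an admissible subcategory $\ka$, the \emph{geometric numerical Grothendieck group} $N(\ka)$ is the quotient
of $K_0(\overline{\ka})$ by the kernel of the Euler form $\chi$. The left and right kernels agree by Serre
duality. The group $N(\ka)$ is a $\Gamma$-lattice with an invariant bilinear form, and it depends only on the
equivalence class of $\ka$. We write $N(X)$ for $N(\Db(X))$. We call $\ka$ a \emph{phantom} if $N(\ka)=0$. This
is weaker than the usual conditions imposed on $\overline{\ka}$.

Inclusion and projection functors have adjoints, so they preserve numerically trivial classes. Hence
\begin{equation}\label{eq:split}
N(X)=N(\ka_1)\oplus\dots\oplus N(\ka_n),\qquad \chi\bigl(N(\ka_j),N(\ka_i)\bigr)=0\quad\text{for }j>i,
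\end{equation}
and the sum is $\Gamma$-equivariant. The Gram matrix is block triangular. So if $\chi$ is unimodular on $N(X)$,
then it is unimodular on each $N(\ka_i)$. This applies when $\dim X\leq1$. It also applies to geometrically
rational surfaces, which have full exceptional collections over $\overline{k}$.

Now let $S$ be a surface. Write $\chi(x)=\chi(\ko_S,x)$. The Riemann-Roch formula reads
\begin{equation}\label{eq:RR}
\begin{split}
\chi(x,y)={}&\rk(x)\,\chi(y)+\rk(y)\,\chi(x)-\rk(x)\,\rk(y)\,\chi(\ko_S)\\
&+\rk(y)\,c_1(x)\cdot K_S-c_1(x)\cdot c_1(y).
\end{split}
\end{equation}
Testing against points and line bundles, we see that $x$ is numerically trivial if and only if $\rk(x)=0$,
$c_1(x)$ is numerically trivial and $\chi(x)=0$. Integral combinations of points and line bundles realize all
values of these three invariants. We obtain an isomorphism of $\Gamma$-lattices
\begin{equation}\label{eq:coordinates}
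(\rk,c_1,\chi):N(S)\xrightarrow{\ \sim\ }\ZZ\oplus\Num(\Sb)\oplus\ZZ,
\end{equation}
where $\Gamma$ acts trivially on both copies of $\ZZ$.

\subsection{Conic bundles}
Let $\pi:S\to\PP^1$ be a conic bundle with fiber class $F$. Then
\begin{equation}\label{eq:natural}
\Db(S)=\sod{\kc,\ko_S,\ko_S(F)},
\end{equation}
where $\kc$ is equivalent to the derived category of modules over the even Clifford algebra \cite{Ku08}. If $S$
is minimal, and is neither rational nor birational to a quadric, then $\kc$ is by definition the
Griffiths-Kuznetsov component of \cite{BD}.

\section{Blow-ups and the definition of the Griffiths-Kuznetsov lattice}

Let $S$ be a surface. An ample divisor on $S$ has a $\Gamma$-invariant class, which is orthogonal to
$\Num(\Sb)^-$. By the Hodge index theorem, the intersection form is negative definite on $\Num(\Sb)^-$.

\begin{definition}\label{def:lambda}
Let $L_S=\Num(\Sb)^-(-1)$. The \emph{Griffiths-Kuznetsov lattice} of $S$ is $\Lambda_S=L_S^{\mathrm{ess}}$.
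\end{definition}

\begin{prop}\label{prop:birational}
If $p:W\to S$ is a birational morphism of surfaces, then $\Lambda_W=p^*\Lambda_S$.
\end{prop}

\begin{proof}
The morphism $p$ is a composition of blow-ups of closed points, so we may assume that it is one such blow-up.
Let $\Omega$ be the set of geometric points of the center. Then
$\Num(\overline{W})=p^*\Num(\Sb)\perp\ZZ[\Omega](-1)$. Hence $L_W=p^*L_S\perp A(\Omega)$, and we conclude by
\eqref{eq:additive}.
\end{proof}

A birational map $S\dashrightarrow S'$ is resolved by birational morphisms $p:W\to S$ and $q:W\to S'$. The
equality $p^*\Lambda_S=q^*\Lambda_{S'}$ shows that $q_*p^*$ is an equivariant isometry from $\Lambda_S$ to
$\Lambda_{S'}$. This proves Theorem \ref{thm:lattice}(1).

\begin{proof}[Proof of Theorem \ref{thm:lattice}(3)]
The lattices $D_r$ for $r\geq4$ and $E_6,E_7,E_8$ are indecomposable. They have rank at least $4$ and
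discriminant at most $4$, whereas $A_n$ has discriminant $n+1$. So they are not negligible, whatever the action.
We go through the two cases of Proposition \ref{prop:minimal}.

\medskip

{\bf Picard rank 1.} Here $L_S=K_S^\perp(-1)$. For $d\leq4$, it is one of the lattices just listed. For $d\geq5$,
it is a sum of lattices of type $A$, on each of which $\Gamma$ acts through the Weyl group without nonzero
invariant vectors. All its blocks are then negligible.

\medskip

{\bf Picard rank 2.} Choose a section $\Sigma$ over $\overline{k}$. Let $C_i$ be the component of the $i$-th
singular fiber which does not meet $\Sigma$. The classes $\Sigma,F,C_1,\dots,C_r$ form a basis of $\Pic(\Sb)$,
and $L_S$ is the orthogonal of $K_S$ and $F$. A class orthogonal to $F$ has the form $bF+\sum a_iC_i$, and it is
orthogonal to $K_S$ if and only if $2b+\sum a_i=0$. Put $v_i=C_i-F/2$. Then $-v_i\cdot v_j=\delta_{ij}$, and
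$$L_S=\Bigl\{\sum a_iv_i\ :\ a_i\in\ZZ,\ \sum a_i\text{ is even}\Bigr\}=D_r.$$
This settles the case $r\geq4$, that is, $d\leq4$.

The group $\Gamma$ permutes the $v_i$ up to sign. The orthogonal projection of $\Sigma$ to $L_S\otimes\QQ$ is
$w=\frac12\sum v_i$. For $\gamma\in\Gamma$ we have $\gamma w-w=\gamma\Sigma-\Sigma\in L_S$. Hence $\gamma$ changes
an even number of signs, that is, it acts through the Weyl group of $D_r$. Since $L_S$ has no nonzero invariant
vectors, this excludes $r=1$. For $r=0,2,3$, the lattice is $0$, $A_1\perp A_1$ or $A_3$, and its blocks are
negligible as in the first case.
\end{proof}

\begin{example}
Let $\mathrm{char}(k)\neq2$, and let $P\in k[x]$ be an irreducible cubic whose discriminant $a$ is not a square.
The surface $y^2-az^2=P(x)$ is stably rational \cite{BCSS}, so its Picard module is stably permutation. It has a
minimal conic bundle model with four singular fibers, so its lattice is $D_4$. Since $\Lambda_{\PP^2}=0$, the
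surface is irrational.
\end{example}

\begin{remark}
In the same way, we recover the classical theorem that minimal geometrically rational surfaces of degree at
most $4$ are irrational, which is usually proved by the Noether-Fano method \cite{Is96}.
\end{remark}

\section{Arbitrary semiorthogonal decompositions}

The Euler form is not symmetric, so the sum \eqref{eq:split} is only semiorthogonal. On a surface, this
asymmetry disappears when we pass to $N(S)^-$.

\begin{lemma}\label{lem:key}
For a surface $S$, the first Chern class is an equivariant isometry $(N(S)^-,\chi)\simeq L_S$. In particular,
$\chi$ is symmetric and positive definite on $N(S)^-$.
\end{lemma}

\begin{proof}
By \eqref{eq:coordinates}, we have $N(S)^-=0\oplus\Num(\Sb)^-\oplus0$. For classes of rank zero, \eqref{eq:RR}
gives $\chi(x,y)=-c_1(x)\cdot c_1(y)$.
\end{proof}

From now on we identify $L_S$ with $N(S)^-$.

\begin{definition}
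For an admissible subcategory $\ka\subset\Db(S)$, let $L(\ka)$ be the definite $\Gamma$-lattice
$(N(\ka)^-,\chi)$, and let $\Lambda(\ka)=L(\ka)^{\mathrm{ess}}$.
\end{definition}

\begin{prop}\label{prop:orthogonal}
If $\Db(S)=\sod{\ka_1,\dots,\ka_n}$, then
$$L_S=L(\ka_1)\perp\dots\perp L(\ka_n)\qquad\text{and}\qquad
\Lambda_S=\Lambda(\ka_1)\perp\dots\perp\Lambda(\ka_n).$$
The same holds for a decomposition of an admissible subcategory of $\Db(S)$.
\end{prop}

\begin{proof}
Applying $M\mapsto M^-$ to \eqref{eq:split}, we get $L_S=\bigoplus L(\ka_i)$. This sum is semiorthogonal for a
form which is symmetric by Lemma \ref{lem:key}, so it is orthogonal. The second equality follows from
\eqref{eq:additive}. The argument for an admissible subcategory is identical.
\end{proof}

\begin{prop}\label{prop:curves}
If an admissible subcategory $\ka\subset\Db(S)$ is a phantom or is representable in dimension $1$, then
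$\Lambda(\ka)=0$.
\end{prop}

\begin{proof}
The case of a phantom is clear. By Proposition \ref{prop:orthogonal}, we may assume that $\ka$ is equivalent to
an admissible subcategory of $\Db(Y)$, with $Y$ connected of dimension at most $1$. Let $\Omega$ be the
transitive $\Gamma$-set of connected components of $\overline{Y}$. Then $N(Y)=\ZZ[\Omega]\otimes H$, where
$\Gamma$ acts trivially on $H$. If $Y$ is a point, then $H=\ZZ$. If $Y$ is a curve, then $H=\ZZ^2$ records rank
and degree, and its Gram matrix is
$\left(\begin{smallmatrix}1-g&1\\-1&0\end{smallmatrix}\right)$.

The category $\overline{\ka}$ is thick and $\Gamma$-stable. So it splits along the components of $\overline{Y}$,
and $N(\ka)=\ZZ[\Omega]\otimes H_0$ for a unimodular direct summand $H_0$ of $H$. Thus
$L(\ka)=A(\Omega)\otimes H_0$. Suppose that this lattice is not zero. By Lemma \ref{lem:key}, the form on $H_0$
is symmetric and positive definite. This excludes rank $2$. Hence $H_0$ is generated by a vector of norm $1$,
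and $L(\ka)=A(\Omega)$ is negligible.
\end{proof}

This completes the proof of Theorem \ref{thm:lattice}. The next lemma describes the components which do not
contribute to $\Lambda_S$.

\begin{lemma}\label{lem:permutation}
Let $S$ be geometrically rational, and let $\kb\subset\Db(S)$ be admissible with $\Lambda(\kb)=0$. Then
$N(\kb)\oplus\ZZ^a$ is a permutation module for some $a\geq0$.
\end{lemma}

\begin{proof}
Put $M=N(\kb)$ and $L=M^-$. The form $\chi$ is unimodular on $M$, and $L$ is primitive. So the map
$x\mapsto\chi(-,x)|_L$ is an equivariant surjection from $M$ to the dual lattice $L^*$. It extends the inclusion
$L\subset L^*$. Hence it induces a surjection $f:M/L\to L^*/L$ and an isomorphism of $\Gamma$-modules
$$M\simeq L^*\times_{L^*/L}M/L.$$
By assumption, $L\simeq A(\Omega_1)\perp\dots\perp A(\Omega_m)$. The same argument applies to the unimodular
lattice $P=\bigoplus\ZZ[\Omega_j]$, for which $P^-\simeq L$. It gives a surjection $g:P/L\to L^*/L$ and an
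isomorphism $P\simeq L^*\times_{L^*/L}P/L$.

The groups $M/L$ and $P/L$ are free, with trivial action. Lifting $f$ through $g$ and $g$ through $f$, we see
that the maps $(f,0)$, $(f,g)$ and $(0,g)$ from $M/L\oplus P/L$ to $L^*/L$ differ by automorphisms of their
source. Taking fiber products with $L^*$ gives $M\oplus P/L\simeq P\oplus M/L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:lattice}(1) and (3), the lattice $\Lambda_S$ is nonzero and indecomposable. By Proposition
\ref{prop:orthogonal}, exactly one component $\ka$ has $\Lambda(\ka)\neq0$, and $\Lambda(\ka)=\Lambda_S$.
Proposition \ref{prop:curves} now gives (1), and Lemma \ref{lem:permutation} gives (3).

For (2), let $p:W\to S$ and $q:W\to S'$ resolve the birational map. The functor in question is the restriction
of $q_*p^*$ to $\ka$, followed by the projection to $\ka'$. Pull-backs commute with $c_1$, so Proposition
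\ref{prop:birational} gives $p^*\Lambda_S=q^*\Lambda_{S'}$ inside $N(W)^-$. Since $q_*q^*$ is the identity,
$q_*p^*$ maps $\Lambda(\ka)=\Lambda_S$ isometrically onto $\Lambda_{S'}=\Lambda(\ka')$. The projection to $\ka'$
is the identity on $N(\ka')$.
\end{proof}

\begin{corollary}
Let $\ka$ be an essential component on $S$ as in Theorem \ref{thm:main}. If $\ka$ is equivalent to an
admissible subcategory of $\Db(S')$ for a geometrically rational surface $S'$, then
$\Lambda_{S'}\simeq\Lambda_S$. In particular, $S'$ is not rational.
\end{corollary}

\begin{proof}
The lattice $\Lambda(\ka)\simeq\Lambda_S$ is a nonzero orthogonal summand of $\Lambda_{S'}$, and the latter is
zero or indecomposable.
\end{proof}

\section{Rationality}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
The implication (1)$\Rightarrow$(2) is proved in \cite{AB}, and (2)$\Rightarrow$(3) is clear. The implication
(1)$\Rightarrow$(5) follows by resolving a birational map to $\PP^2$. If (5) holds, then $L_S$ is an orthogonal
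summand of a sum of negligible blocks, so (4) follows from \eqref{eq:additive}.

Assume (3). Theorem \ref{thm:lattice}(2) gives $\Lambda_S=0$. Let $V_1,\dots,V_m\in\Db(S)$ be the images of the
fields $l_i$ under the embeddings $\Db(l_i)\to\Db(S)$. Over $\overline{k}$, the object $V_i$ splits into
orthogonal exceptional objects, indexed by the transitive $\Gamma$-set $\Omega_i$ of $k$-embeddings
$l_i\to\overline{k}$. By \eqref{eq:split}, we have $N(S)=\bigoplus\ZZ[\Omega_i]$. So $N(S)^\Gamma$ is generated
by the classes of the $V_i$. The class of a geometric point is invariant, so it is the image of some
$x\in K_0(S)$. Then $x$ has rank $0$, its first Chern class is numerically trivial, and $\chi(x)=1$. By
Riemann-Roch, the class $-c_2(x)\in\mathrm{CH}_0(S)$ has degree $1$. This proves (4).

Finally, assume (4). A minimal model $S_0$ of $S$ has a zero-cycle of degree $1$, and $\Lambda_{S_0}=0$. By
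Theorem \ref{thm:lattice}(3), its degree is at least $5$. It is rational by Proposition \ref{prop:large}.
\end{proof}

\section{A conic bundle of degree $-7$}

We now prove Theorem \ref{thm:example}. Consider surfaces $S\subset\PP^2\times\PP^1$ of bidegree $(2,5)$, with
equation
$$\sum_{i=0}^5q_i(x_0,x_1,x_2)\,s^it^{5-i}=0.$$
We assume that $S$ is smooth and that $q_0,\dots,q_5$ form a basis of the space of quadratic forms. Both
conditions define dense open subsets of the parameter space $\PP^{35}$. The second projection is a conic bundle.
By adjunction, $\omega_S=\ko_S(-1,3)$, so $K_S^2=-7$ and there are $15$ singular geometric fibers. The lattice
$N(S)$ has rank $19$.

\begin{lemma}\label{lem:exists}
There is such a surface over $\QQ$ for which $\Gamma$ acts transitively on the $30$ components of the singular
fibers. It is minimal, and $L_S=\Lambda_S=D_{15}$.
\end{lemma}

\begin{proof}
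Consider the triples consisting of a surface, a point $u\in\PP^1$, and a line $\ell\subset\PP^2$ such that
$\ell\times\{u\}$ lies on the surface. They form a projective bundle over $\PP^1\times(\PP^2)^\vee$. This
variety is irreducible, and it is generically finite of degree $30$ over $\PP^{35}$. Hilbert's irreducibility
theorem gives the first claim.

By transitivity, $\Pic(\Sb)^\Gamma$ has rank $2$. The computation in the proof of Theorem
\ref{thm:lattice}(3) then gives $L_S=D_{15}$. If $S$ were not minimal, it would contract to a surface of Picard
rank $1$. The lattice of such a surface has rank at most $8$, which contradicts Proposition
\ref{prop:birational}.
\end{proof}

Fix such a surface. It is not birational to a plane or a quadric, whose lattices are zero. So the category $\kc$
in \eqref{eq:natural} is its Griffiths-Kuznetsov component in the sense of \cite{BD}. Put $\ko_S(D)=\ko_S(-1,1)$.

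\begin{lemma}\label{lem:triple}
The collection $\ko_S,\ko_S(D),\ko_S(2D)$ is exceptional.
\end{lemma}

\begin{proof}
Line bundles on $S$ are exceptional, so we must show that $\ko_S(1,-1)$ and $\ko_S(2,-2)$ have no cohomology.
On $\PP^2\times\PP^1$, the first sheaf is the cokernel of $\ko(-1,-6)\to\ko(1,-1)$, and both terms are acyclic.
The second is the cokernel of $\ko(0,-7)\to\ko(2,-2)$. These two line bundles have cohomology only in degree
$1$, and the induced map
$$H^1(\PP^1,\ko(-7))\longrightarrow H^0(\PP^2,\ko(2))\otimes H^1(\PP^1,\ko(-2))$$
sends $s^{-i-1}t^{i-6}$ to $q_i\otimes(st)^{-1}$ for $i=0,\dots,5$. It is an isomorphism because the $q_i$ form
a basis.
\end{proof}

Let $\kr$ be the right orthogonal of this collection. Then $N(\kr)$ has rank $16$, while $N(\kc)$ has rank $17$.
It remains to see that no further decomposition can change these numbers.

\begin{lemma}\label{lem:clifford}
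In any semiorthogonal decomposition of $\kc$, all the components but one are phantoms.
\end{lemma}

\begin{proof}
Let $\kb$ be a component other than the essential one. Since $L_S$ is indecomposable, Proposition
\ref{prop:orthogonal} gives $L(\kb)=0$. So $N(\kb)$ is a primitive sublattice of the rank two lattice
$M=N(\kc)^\Gamma$, and $\chi$ is unimodular on $N(\kb)$.

By \eqref{eq:RR}, the sublattice $N(\kc)$ is defined by the equations $\chi(x)=0$ and $\rk(x)=-c_1(x)\cdot F$.
An invariant divisor class has the same degree on the two components of a singular fiber. Hence every $x\in M$
has even rank. In the coordinates \eqref{eq:coordinates}, the classes $u=(0,F,0)$ and $v=(2,K_S,0)$ lie in $M$
and span $M\otimes\QQ$. Formula \eqref{eq:RR} gives
$$\chi(u,u)=0,\qquad\chi(v,u)=2,\qquad\chi(u,v)=-2,\qquad\chi(v,v)=K_S^2-4=-11.$$
It follows that, for $x\in M$ of rank $2b$,
$$\chi(x,x)=-11b^2\qquad\text{and}\qquad\chi(x,u)=2b.$$
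By the first equality, $M$ has no unimodular sublattice of rank $1$. The vector $u$ is primitive, so the second
equality shows that $M$ itself is not unimodular. Therefore $N(\kb)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
By Lemma \ref{lem:clifford}, the essential component $\ka$ of any refinement of \eqref{eq:natural} has
$N(\ka)=N(\kc)$, which has rank $17$. Let $\ka'$ be the essential component of a refinement of the decomposition
given by Lemma \ref{lem:triple}. Then $L_S\subset N(\ka')\subset N(\kr)$. The sublattice $L_S=D_{15}$ is
primitive of discriminant $4$, while $N(\ka')$ is unimodular. So $N(\ka')$ has rank greater than $15$, and hence
rank $16$.
\end{proof}

In particular, $\kc$ is not equivalent to an admissible subcategory of any component of the second
decomposition. What the two decompositions have in common is the lattice $D_{15}$ with its Galois action.

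\end{document}
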